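\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{conv}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Ent}{Ent}

\title{Stability and instability of physical measures for exponentially mixing maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exponential mixing does not imply stochastic stability. We give an explicit real-analytic diffeomorphism of a closed flat five-manifold under which every Lipschitz density converges exponentially fast to one hyperbolic Bernoulli SRB measure. Under small additive noise, uniform or Gaussian for instance, the stationary measures concentrate away from the support of that measure. We also show that such behaviour requires dissipation: for any exponentially mixing map, the effect of the noise on the invariant measure is bounded in terms of the entropy it produces. In particular, stability does hold, with a H\"older rate, when there is a positive H\"older invariant density.
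\end{abstract}

\maketitle

\section{Introduction}

A physical measure is useful as a description of a chaotic system when it has two further properties. Smooth distributions of initial conditions should approach it quickly, and it should change little when a small random error is made at each step. The first property is exponential mixing and the second is stochastic stability. This paper is about whether the first implies the second.

In the classical settings the two come together. This is so for expanding maps \cite{BY}, hyperbolic attractors \cite{Kif88,You86}, unimodal maps of Benedicks--Carleson type \cite{BaV} and H\'enon-like maps \cite{BeV}; see \cite{Via} and \cite[Appendices D and E]{BDV} for surveys. For $S$-unimodal maps the implication is a theorem: exponential decay of correlations forces the Collet--Eckmann condition \cite{NS}, and this gives stochastic stability \cite{Shen}. Exponential mixing has also turned out to be a very strong hypothesis for general diffeomorphisms. It implies the Bernoulli property in the conservative case \cite{DKRH}, and an exponentially fast limit of iterates of volume is an SRB measure \cite{BORH}.

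The general results that derive stability from mixing all need a second hypothesis, which concerns the \emph{perturbed} system. Keller and Liverani \cite{KL} assume a Lasota--Yorke inequality that is uniform in the perturbation. Froyland, Gonz\'alez-Tokman and Quas \cite{FGTQ} do the same for cocycles over an ergodic invertible base. Galatolo \cite{Gal} assumes a uniform bound on a strong norm of the perturbed invariant measures. The examples of Keller \cite{Kel} and of Blank and Keller \cite{BK} show that such a hypothesis is needed for maps with a corner on a periodic orbit, under perturbations adapted to that orbit. For a smooth map and ordinary additive noise, the question has, as far as we know, remained open.

We answer it in the negative. Our accompanying stability results adapt the method of \cite{FGTQ}, where the difference between perturbed and unperturbed compositions is expanded in a telescoping sum, and the smallness of each term in a weak norm is played against the decay of the unperturbed system. We keep the sum and discard the Lasota--Yorke inequality. Regularity of the stationary density at the scale of the noise is obtained instead from a balance of entropy. This proves stability whenever little entropy is produced, so a counterexample must hold the noisy orbits in a region where volume is contracted. We build such a region in a cocycle of diffeomorphisms of $\T^3$ over a toral automorphism.

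Several ingredients are borrowed. Bounding the effect of noise by a quantity that it dissipates is the method of Feng and Iyer \cite{FI} and of Coti Zelati, Delgadino and Elgindi \cite{CZDE} for volume-preserving systems. Entropy production under noise was studied by Ruelle \cite{Rue}. Our example contains a version of Bowen's attracting heteroclinic cycle \cite{Tak}. It is well known that noise equalizes the times spent near the saddles of such a cycle, and can change the route that orbits take \cite{SH,ASK,Bak}. The way noise lifts orbits off our attractor is the bubbling of Ashwin, Buescu and Stewart \cite{ABS}. What is new is a set that true orbits leave exponentially fast but that holds almost all of the stationary mass.

\subsection{Statement of the main results}
Let $F$ be a map of a closed flat manifold with normalized volume $m$. We perturb it to the Markov chain
\begin{equation}\label{eq:chain}
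x_{n+1}=F(x_n)+\ep\zeta_n,
\end{equation}
where the $\zeta_n$ are independent with density $Q$. We allow any radial, rapidly decaying $Q$ that is bounded below near the origin. The definitions are in \S\ref{S:stab}, and the precise statements are Theorems~\ref{thm:example} and~\ref{thm:stab}.

\medskip
\textbf{Theorem A:} \textit{(Exponential mixing without stochastic stability).}
There are a real-analytic diffeomorphism $F$ of a closed flat $5$-manifold, a hyperbolic Bernoulli SRB measure $\mu$ whose basin has full volume, and $C,\gamma>0$ such that
\[
\Big|\int f\cdot\varphi\circ F^n\,dm-\int f\,dm\int\varphi\,d\mu\Big|\le Ce^{-\gamma n}\|f\|_{\Lip}\|\varphi\|_{\Lip}
\]
for all Lipschitz $f,\varphi$ and all $n\ge0$. Yet, for every $Q$, every limit as $\ep\to0$ of stationary measures of \eqref{eq:chain} has support disjoint from that of $\mu$.

\medskip
\textbf{Theorem B:} \textit{(Instability requires entropy production).}
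Let $F$ be any nonsingular map that mixes exponentially to $\mu$ in the sense above. Let $f_\ep$ be a stationary density and $e_\ep$ its entropy production. Then the $L^1$ distance from $f_\ep$ to the mollification of $\mu$ at scale $\ep$ is $O(|\log\ep|\sqrt{e_\ep}+\ep)$.

\medskip
\textbf{Theorem C:} \textit{(Stability of positive densities).}
If, in Theorem B, $\mu$ has a positive $s$-H\"older density $h$, then $\|f_\ep-h\|_1=O(\ep^s|\log\ep|)$.

\subsection{Structure of the paper}
Theorems B and C are proved in \S\ref{S:stab}. The example is defined in \S\ref{S:example}, where Theorem A is reduced to three statements: one on true orbits and two on noisy orbits. These are proved in \S\ref{S:tech}.

\section{A stability result}\label{S:stab}

\subsection{Preliminaries}
Let $\T=\R/2\pi\Z$ and $M=\T^d/G$, where $G$ is a finite group of isometries acting freely. Functions on $M$ are identified with $G$-invariant functions on $\T^d$, and $m$ denotes normalized volume on any of these spaces. The norm $\|\cdot\|_{\Lip}$ is the supremum norm plus the Lipschitz constant. We write $\tau_wf(x)=f(x-w)$.

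Let $F\colon M\to M$ be measurable and nonsingular, with transfer operator $\cL$ on $L^1(m)$. For a radial probability density $Q$ on $\R^d$, the chain \eqref{eq:chain} is well defined on $M$. It acts on densities by
\[
\cL_\ep=K_\ep\cL,\qquad K_\ep f=\int Q(w)\,\tau_{\ep w}f\,dw .
\]

\begin{defn}
An invariant measure $\mu$ is \textbf{stochastically stable} if all stationary probability measures $\mu_\ep$ of \eqref{eq:chain} converge weakly to $\mu$ as $\ep\to0$.
\end{defn}

\begin{conv}
Throughout, $\ep$ is sufficiently small and $L=|\log\ep|$. The letters $C,c$ denote positive constants that may depend on $F$ and $Q$, but not on $\ep$, on time or on the initial point.
\end{conv}

\subsection{Setting}
We use two hypotheses.
\begin{itemize}
\item[(\textbf{H1})] $Q$ is a radial probability density, bounded below by a positive constant near $0$, and $\sup_w(1+|w|)^jQ(w)<\infty$ for every $j\ge0$.
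\item[(\textbf{H2})] There are an invariant probability measure $\mu$ and $C,\gamma>0$ such that, for all Lipschitz $f,\varphi$ and all $n\ge0$,
\[
\Big|\int f\cdot\varphi\circ F^n\,dm-\int f\,dm\int\varphi\,d\mu\Big|\le Ce^{-\gamma n}\|f\|_{\Lip}\|\varphi\|_{\Lip}.
\]
\end{itemize}
Under (H1), a stationary probability measure $\mu_\ep$ has a bounded density $f_\ep=\cL_\ep f_\ep$. With $\Ent(f)=\int f\log f\,dm$, we define its \textbf{entropy production} as
\[
e_\ep=\Ent(\cL f_\ep)-\Ent(f_\ep).
\]
For a $C^1$ diffeomorphism, a change of variables gives $e_\ep=-\int\log|\det DF|\,d\mu_\ep$. The next lemma takes the place of the uniform Lasota--Yorke inequality.

\begin{lem}\label{lem:ent}
Assume (H1) and let $g=\cL f_\ep$. Then $e_\ep\ge0$, and
\[
\|\tau_{\ep w}g-g\|_1\le C(1+|w|)\sqrt{e_\ep}\qquad\text{for all }w\in\R^d .
\]
The same bound holds with $f_\ep$ in place of $g$.
\end{lem}

\begin{proof}
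We may assume $\Ent(g)<\infty$. Put $\Delta(w)=\|\tau_{\ep w}g-K_\ep g\|_1$. Since $f_\ep=K_\ep g$, Pinsker's inequality gives
\[
e_\ep=\int Q(w)\int\tau_{\ep w}g\,\log\frac{\tau_{\ep w}g}{K_\ep g}\,dm\,dw\ge\frac12\int Q(w)\Delta(w)^2\,dw .
\]
Choose $r>0$ with $Q\ge c$ on $B(0,2r)$. For $|w|,|w'|\le r$ we have $\|\tau_{\ep w}g-g\|_1\le\Delta(w+w')+\Delta(w')$. Averaging over $w'$ proves the bound for $|w|\le r$, and subadditivity in $w$ extends it to all $w$. Finally, $K_\ep$ commutes with translations and contracts $L^1$.
\end{proof}

\subsection{Stability of invariant densities}
Let $J_\ep$ be convolution with $\ep^{-d}J(\cdot/\ep)$, for a fixed smooth radial probability density $J$ supported in the unit ball.

\begin{thm}\label{thm:stab}
Assume (H1) and (H2). Every stationary density satisfies
\begin{equation}\label{eq:stab}
\|f_\ep-J_\ep\mu\|_1\le C\big(L\sqrt{e_\ep}+\ep\big).
\end{equation}
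If $\mu$ has a positive density $h$ that is H\"older of exponent $s\in(0,1]$, then $\|f_\ep-h\|_1\le C\ep^sL$.
\end{thm}

\begin{proof}
There are three steps.

\smallskip
\textit{(I). The stationary density is almost invariant.}
Integrating the bound of Lemma~\ref{lem:ent} against $Q$ and against $J$ gives
\[
\|(\cL_\ep-\cL)f_\ep\|_1\le C\sqrt{e_\ep},\qquad\|J_\ep f_\ep-f_\ep\|_1\le C\sqrt{e_\ep}.
\]
We apply the identity
\[
\cL_\ep^n-\cL^n=\sum_{j=0}^{n-1}\cL^j(\cL_\ep-\cL)\cL_\ep^{n-j-1}
\]
to $f_\ep$. As $\cL$ contracts $L^1$, we obtain
\begin{equation}\label{eq:almost}
\|f_\ep-\cL^nJ_\ep f_\ep\|_1\le C(n+1)\sqrt{e_\ep}.
\end{equation}

\smallskip
\textit{(II). Mixing at the scale of the noise.}
Let $|\psi|\le1$ and $\varphi=J_\ep\psi$. Then $\|\varphi\|_{\Lip}\le C\ep^{-1}$ and $\|J_\ep f_\ep\|_{\Lip}\le C\ep^{-d-1}$. For $n=\lceil(d+3)L/\gamma\rceil$, (H2) and \eqref{eq:almost} yield
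\[
\Big|\int\psi\,(J_\ep f_\ep-J_\ep\mu)\,dm\Big|=\Big|\int\varphi f_\ep\,dm-\int\varphi\,d\mu\Big|\le C\big(L\sqrt{e_\ep}+\ep\big).
\]
Taking the supremum over $\psi$ and using step (I) once more proves \eqref{eq:stab}.

\smallskip
\textit{(III). Positive densities.}
Let $g=\cL f_\ep$. Since $\cL h=h$, the function $g$ is bounded, and Jensen's inequality gives $\int g\log(g/h)\,dm\le\int f_\ep\log(f_\ep/h)\,dm$. As $Q$ is even, it follows that
\[
e_\ep\le\int(g-K_\ep g)\log h\,dm=\frac12\int Q(w)\int(g-\tau_{\ep w}g)(\log h-\tau_{\ep w}\log h)\,dm\,dw .
\]
By Lemma~\ref{lem:ent} the right side is at most $C\ep^s\sqrt{e_\ep}$, so $\sqrt{e_\ep}\le C\ep^s$. Now use \eqref{eq:stab} and $\|J_\ep h-h\|_1\le C\ep^s$.
\end{proof}

\section{The example}\label{S:example}

\subsection{Setting: a cocycle over a toral automorphism}\label{S:setting}
Fix
\[
\lam=10^{-5},\qquad k=1-\lam,\qquad N=10^{24}.
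\]
We have made no attempt to optimize these numbers. For $v=(a,b,\xi)\in\T^3$ write $\alpha=\cos a$, $\beta=\cos b$, $\chi=\cos\xi$, and let $|\xi|\in[0,\pi]$ be the distance from $\xi$ to $0$. For $\vartheta\in[0,1]$, let $X_\vartheta$ be the vector field
\begin{equation}\label{eq:X}
\begin{aligned}
\dot a&=(\beta-k\chi\alpha)\sin a,\\
\dot b&=(-\alpha-k\chi\beta)\sin b,\\
\dot\xi&=R\sin\xi,\qquad R=3\lam(\alpha\beta-k\chi\alpha^2+\lam)+1-\chi-8\vartheta,
\end{aligned}
\end{equation}
and let $\phi_\vartheta$ be its time-one map. For $\om\in\T^2$ put
\[
A=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad\theta(\om)=(\cos\om_1\cos\om_2)^{2N},\qquad\tilde F(\om,v)=\big(A\om,\phi_{\theta(\om)}(v)\big).
\]
Then $\tilde F$ is a real-analytic diffeomorphism of $\T^5$.

Let $G\cong(\Z/2)^2$ be generated by the isometries $(\om_1,a)\mapsto(\om_1+\pi,-a)$ and $(\om_2,b)\mapsto(\om_2+\pi,-b)$, each fixing the other coordinates. It acts freely. It commutes with $\tilde F$, because $A\equiv I\pmod2$, $\theta$ is $\pi$-periodic in each variable, and \eqref{eq:X} is symmetric under $a\mapsto-a$ and $b\mapsto-b$. Hence $\tilde F$ induces a real-analytic diffeomorphism $F$ of $M=\T^5/G$, which is the product of two flat Klein bottles and a circle.

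The four points $(\pm\pi/2,\pm\pi/2,\pi)$ are zeros of every $X_\vartheta$. We call them \emph{sinks}. The group $G$ permutes them freely, so for each sink $v^*$ the torus $\T^2\times\{v^*\}$ embeds in $M$, with the same image. Let $\mu$ be the image of Lebesgue measure on this torus.

\begin{thm}\label{thm:example}
The pair $(F,\mu)$ has the following properties.
\begin{itemize}
\item[(i)] $\mu$ is a hyperbolic SRB measure. It is Bernoulli, and its correlations decay exponentially for Lipschitz observables.
\item[(ii)] (H2) holds, and the basin of $\mu$ has full volume.
\item[(iii)] For every $Q$ satisfying (H1) and all small $\ep$, every stationary measure satisfies
\[
\mu_\ep\big\{|\xi|\le\ep^{1/10}\big\}\ge1-2\ep .
\]
Every accumulation point of $\mu_\ep$ as $\ep\to0$ is carried by four invariant two-dimensional tori in $\{\xi=0\}$.
\end{itemize}
Since $\mu$ is carried by $\{\xi=\pi\}$, it is not stochastically stable.
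\end{thm}

We record the geometry of \eqref{eq:X}. The sets $\{\sin a=0\}$, $\{\sin b=0\}$ and $\{\sin\xi=0\}$ are invariant. The function $H=|\sin a\sin b|$ satisfies
\begin{equation}\label{eq:H}
\dot H=-k\chi(\alpha^2+\beta^2)H,\qquad\alpha^2+\beta^2\ge1-H^2 .
\end{equation}
On the torus $\{\xi=0\}$ the field does not depend on $\vartheta$. There the four \emph{sources} $(\pm\pi/2,\pm\pi/2,0)$ repel, and all other orbits approach the heteroclinic network
\[
\cN=\{\xi=0,\ H=0\}.
\]
This network consists of four \emph{saddles}, with $a,b\in\{0,\pi\}$, and eight edges on which the field does not vanish. A saddle has type I if $\alpha\beta=1$ and type II if $\alpha\beta=-1$. Each edge joins saddles of different types. At a saddle $DX_\vartheta$ is diagonal, with the following entries:
\begin{equation}\label{eq:eig}
\begin{array}{c|ccc}
&a&b&\xi\\\hline
\text{type I}&\lam&-1-k&6\lam^2-8\vartheta\\
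\text{type II}&-1-k&\lam&-6\lam k-8\vartheta
\end{array}
\end{equation}

The idea of the example can be read from \eqref{eq:eig}, taking $\vartheta=0$. Along a true orbit near $\cN$, each stay near a saddle is about $2/\lam$ times longer than the one before. So the slow growth of $\xi$ at a saddle of type I outweighs all the earlier contraction, and the orbit escapes to a sink. With noise, all the stays have length of order $L/\lam$, and the contraction at type II wins. The term $-8\vartheta$ is rarely large. It does not disturb the convergence of true orbits, but it lets noisy orbits return from the sinks to $\cN$ with probability polynomial in $\ep$.

\subsection{The unperturbed dynamics}
Off the invariant sets above, we use the coordinates
\[
p=\operatorname{artanh}\alpha,\qquad q=\operatorname{artanh}\beta,\qquad z=-\operatorname{artanh}\chi .
\]
Put $\delta=\lam^4/6000$. The following lemma is proved in \S\ref{pf:conv}.

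\begin{lem}\label{lem:conv}
Let $n$ be sufficiently large. Let $\vartheta\colon[0,n]\to[0,1]$ be piecewise constant with $\int_0^n\vartheta\,dt\le\delta n$. Let $v(t)$ solve $\dot v=X_{\vartheta(t)}(v)$, with $|p|,|q|,|z|\le\delta n$ at time $0$. Then $v(n)$ is within $Ce^{-n/4}$ of the sink $v^*$ at which $\sin a$ and $\sin b$ have the same signs as at $v(0)$.
\end{lem}

We need two classical facts about the hyperbolic automorphism $A$. First, $(A,m)$ is Bernoulli and satisfies (H2) with $\mu=m$ \cite{Bow}. Second, if $\theta$ is continuous and $\delta>\int\theta\,dm$, then
\begin{equation}\label{eq:LD}
m\Big\{\om:\sum_{j<n}\theta(A^j\om)>\delta n\Big\}\le Ce^{-cn};
\end{equation}
see \cite{Kif90,You90}. In our case $\int\theta\,dm=\big(\binom{2N}{N}4^{-N}\big)^2\le1/(\pi N)<\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:example}(i) and (ii)]
The restriction of $F$ to the support of $\mu$ is $A$. At a sink, $DX_\vartheta$ has the eigenvalues $-k\pm i$ in the $(a,b)$ plane and $8\vartheta-2-3\lam^2$ in the $\xi$ direction. The normal Lyapunov exponents of $\mu$ are therefore $-k$, $-k$ and $8\int\theta\,dm-2-3\lam^2$, all negative. So the unstable manifolds of $\mu$ are the unstable lines of $A$, and (i) follows.

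The set where one of $|p|,|q|,|z|$ exceeds $\delta n$ has volume at most $Ce^{-\delta n}$, since $|\sin a|=1/\cosh p$, and similarly for $b$ and $\xi$. By \eqref{eq:LD} and Lemma~\ref{lem:conv},
\begin{equation}\label{eq:track}
\operatorname{dist}\big(\tilde F^n(\om,v),(A^n\om,v^*)\big)\le Ce^{-n/4}
\end{equation}
outside a set of volume $Ce^{-cn}$, where the sink $v^*$ depends only on $v$.

Let $f,\varphi$ be $G$-invariant, with Lipschitz norms at most $1$. By \eqref{eq:track}, and by the mixing of $A$ applied for each fixed $v$,
\begin{align*}
\int f\cdot\varphi\circ\tilde F^n\,dm&=\iint f(\om,v)\,\varphi(A^n\om,v^*)\,dm(\om)\,dm(v)+O(e^{-cn})\\
&=\int\Big(\int f(\om,v)\,dm(\om)\Big)\Big(\int\varphi(\om,v^*)\,dm(\om)\Big)dm(v)+O(e^{-cn}).
\end{align*}
By $G$-invariance, $\int\varphi(\om,v^*)\,dm(\om)=\int\varphi\,d\mu$ for each of the four sinks. This proves (H2).

By the Borel--Cantelli lemma, almost every point satisfies \eqref{eq:track} for all large $n$. Birkhoff's theorem for $A$ then places almost every point in the basin of $\mu$.
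\end{proof}

\subsection{The perturbed dynamics}
Fix $Q$ satisfying (H1). We work with the chain $x_{n+1}=\tilde F(x_n)+\ep\zeta_n$ on $\T^5$, which projects to \eqref{eq:chain} on $M$. Write $x_n=(\om_n,v_n)$ and put
\[
T=\lfloor\ep^{-152}\rfloor .
\]
The next two propositions are proved in \S\ref{pf:enter} and \S\ref{pf:trap}.

\begin{prop}[Entering the trap]\label{prop:enter}
There is an integer $n_*\le CL$ such that, from every initial point, $\operatorname{dist}(v_{n_*},\cN)\le\ep^{1/5}$ with probability at least $\ep^{150}$.
\end{prop}

\begin{prop}[Staying in the trap]\label{prop:trap}
If $\operatorname{dist}(v_0,\cN)\le\ep^{1/5}$, then with probability at least $1-\ep$ we have $|\xi_n|\le\ep^{1/10}$ and $H(v_n)\le1/2$ for all $0\le n\le T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:example}(iii)]
Start the chain from any lift of $\mu_\ep$. By Proposition~\ref{prop:enter} and the Markov property, the probability that $v_n$ fails to come within $\ep^{1/5}$ of $\cN$ by time $T$ is at most
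\[
(1-\ep^{150})^{\lfloor T/n_*\rfloor}\le\exp(-c\ep^{-2}/L)\le\ep .
\]
By Proposition~\ref{prop:trap} and the strong Markov property, $x_T$ lies in the $G$-invariant set $\{|\xi|\le\ep^{1/10},\,H\le1/2\}$ with probability at least $1-2\ep$. The projection of $x_T$ to $M$ has law $\mu_\ep$, which proves the first assertion.

An accumulation point $\nu$ of the measures $\mu_\ep$ is thus carried by $\{\xi=0,\,H\le1/2\}$. It is $F$-invariant, because $F$ is continuous. On this set $H$ decreases to $0$ along orbits, by \eqref{eq:H}, and orbits in the edges of $\cN$ converge to saddles. By Poincar\'e recurrence, $\nu$ is carried by the images in $M$ of the four tori $\T^2\times\{\text{saddle}\}$.
\end{proof}

\begin{rmk}
The quotient by $G$ serves only to make the physical measure unique. On $\T^5$, the map $\tilde F$ has four physical measures whose basins cover almost every point, and every zero-noise limit is singular with respect to all of them.
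\end{rmk}

\begin{rmk}
The support of $\mu$ attracts almost every orbit, but it is not Lyapunov stable. Our results leave open whether there is such an example in which $\mu$ has full support, or in which $M$ is a surface. By Theorem~\ref{thm:stab}, there is none in which $\mu$ has a positive H\"older density.
\end{rmk}

\section{Technical proofs}\label{S:tech}

\subsection{Proof of Lemma~\ref{lem:conv}}\label{pf:conv}
In the coordinates $(p,q,z)$ the equations read
\[
\dot p=-\beta+k\chi\alpha,\qquad\dot q=\alpha+k\chi\beta,\qquad\dot z=R .
\]
In particular $|\dot p|,|\dot q|\le2$. The function $Z=z+3\lam\log\cosh p$ satisfies
\begin{equation}\label{eq:Z}
\dot Z=R+3\lam\alpha\dot p=3\lam^2+1-\chi-8\vartheta\ge3\lam^2-8\vartheta .
\end{equation}
Let $\eta=\lam^2/1000$, so that $3\lam^2\eta=18\delta$. Define $p_*$ by $\tanh p_*=1-\lam/2$, and take $n$ large enough that $p_*+2\le\delta n$.

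\smallskip
\textit{(I). There is $t_1\in[\eta n,n/20]$ with $|p(t_1)|\le p_*$.}
At time $\eta n$ we have $|p|,|q|\le3\eta n$. The equations for $(p,q)$ are odd, so we may suppose that $p>p_*$ at that time. As long as $p>p_*$, we have $\dot q\ge\alpha-k\ge\lam/2$. Hence, after a further time of at most $8\eta n/\lam$, the inequality $q\ge p_*$ holds and persists. At that moment $p\le19\eta n/\lam$, and from then on $\dot p\le-\beta+k\le-\lam/2$. So $p$ reaches $p_*$ by time
\[
\eta n+8\eta n/\lam+38\eta n/\lam^2\le47\eta n/\lam^2\le n/20 .
\]

\smallskip
\textit{(II). Escape from $\{\xi=0\}$.}
We have $Z(0)\ge z(0)\ge-\delta n$. By \eqref{eq:Z},
\[
z(t_1)\ge Z(t_1)-p_*\ge-\delta n+18\delta n-8\delta n-p_*\ge8\delta n+2 .
\]
Where $z\ge1$ we have $\chi\le-3/4$, and hence $\dot z\ge1-8\vartheta$. Since $8\int_0^n\vartheta\,dt\le8\delta n$, a continuity argument gives $z(t)\ge2+t-t_1$ for $t_1\le t\le n$. Therefore $\pi-|\xi(n)|\le2e^{-z(n)}\le2e^{-n/2}$.

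\smallskip
\textit{(III). Convergence of $(a,b)$.}
Let $u=H^{-2}-1$. On $[t_1,n]$ we have $\chi\le-3/4$, so \eqref{eq:H} gives
\[
\dot u=2k\chi(\alpha^2+\beta^2)H^{-2}\le-u .
\]
Also $u(t_1)\le\exp(2|p(t_1)|+2|q(t_1)|)\le\exp(4\delta n+8t_1)\le e^{0.42n}$. Thus $u(n)\le e^{-n/2}$. Finally, $\alpha^2,\beta^2\le1-H^2\le u$, and the signs of $\sin a$ and $\sin b$ never change.\qed

\subsection{Leaving the unstable regions}\label{S:exit}
Put $\rho=\ep^{1/2}$. Given numbers $\vartheta_n\in[0,1]$ and vectors $j_n\in\R^3$, a \emph{path} is a right-continuous curve $v(t)$ that solves $\dot v=X_{\vartheta_n}(v)$ on $[n,n+1)$ and jumps by $j_n$ at time $n+1$. Split the noise as $\zeta_n=(\zeta_n',\zeta_n'')\in\R^2\times\R^3$. Then $v_n$ is the value at time $n$ of the path with $\vartheta_n=\theta(\om_n)$ and $j_n=\ep\zeta_n''$. The sequence $\om_n$ does not depend on the $\zeta_n''$.

Near a saddle, let $x^u$ and $x^s$ be the displacements in the two coordinates $a,b$, with $x^u$ belonging to the eigenvalue $\lam$. For a small $r_0>0$ we consider three kinds of region. Each has a distinguished coordinate and a rate $\nu$.
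\begin{itemize}
\item The \emph{slab} $\{|\xi|\ge\pi-r_0\}$, with coordinate $\xi$ and $\nu=1$.
\item The four \emph{source boxes}, with coordinate $a$ and $\nu=1$.
\item The four \emph{saddle boxes}, with coordinate $x^u$ and $\nu=\lam$.
\end{itemize}
The boxes are the closed cubes of half-side $r_0$ centred at the sources and at the saddles.

\begin{lem}\label{lem:exit}
The following holds if $r_0$ is small enough. Suppose that two paths have the same $\vartheta_i$ and the same jumps for $n\le i<n+\ell$, and that both stay in one of these regions during $[n,n+\ell]$. For the slab, assume also that these $\vartheta_i$ are at least $3/4$. If at time $n$ the paths differ only in the distinguished coordinate, by $w$, then $|w|\le e^{-\nu\ell/2}$.
\end{lem}

\begin{proof}
For each region we give a diagonal matrix $S$ with entries $\pm1$ and a number $\nu'\ge\nu$ such that the quadratic form
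\[
B(D)=2\langle SD,DX_\vartheta\,D\rangle-\nu'\langle SD,D\rangle
\]
is positive definite on the core of the region, that is, on $\{\xi=\pi\}$ or at the centre of the box. Where $\sin\xi=0$, the matrix $DX_\vartheta$ is block diagonal. Its $\xi\xi$ entry is $\chi R$, and the symmetric part of its $(a,b)$ block is
\[
\operatorname{diag}\big(\alpha\beta-k\chi\cos2a,\ -\alpha\beta-k\chi\cos2b\big).
\]
Write $D=(D',D_\xi)$ with $D'\in\R^2$.

On $\{\xi=\pi\}$, with $\vartheta\ge3/4$, we have $\chi R\ge3$. Take $S=\operatorname{diag}(-1,-1,1)$ and $\nu'=5$. Then $B\ge|D'|^2+D_\xi^2$.

At a source take $S=\operatorname{diag}(1,1,-1)$ and $\nu'=1$. Then $B\ge(2k-1)|D'|^2+(1-6\lam^2)D_\xi^2$.

At a saddle take $S=1$ on $x^u$ and $S=-1$ on $x^s$ and $\xi$, with $\nu'=\lam$. By \eqref{eq:eig}, $B\ge\lam D_u^2+D_s^2+(\lam-12\lam^2)D_\xi^2$.

By compactness, $B\ge0$ throughout each region if $r_0$ is small. Each region is convex, once $a$ and $b$ are lifted to $\R$ in the case of the slab. Let $D(t)$ be the difference of the two paths; it has no jumps after time $n$. By the mean value formula, $W=\langle SD,D\rangle$ satisfies $\dot W\ge\nu'W$. Since $W(n)=w^2$ and $W\le8r_0^2\le1$, the lemma follows.
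\end{proof}

In a saddle box, each of $x^u,x^s,\xi$ satisfies an equation $\dot x=\varrho(t)x$, because the coordinate planes are invariant. By \eqref{eq:eig}, we may fix $r_0<1/10$ so that Lemma~\ref{lem:exit} holds and
\begin{equation}\label{eq:rates}
\varrho\le2\lam\ \text{ for }x^u,\qquad\varrho\le-1\ \text{ for }x^s,\qquad
\begin{cases}\varrho\le7\lam^2&\text{for $\xi$, in type I},\\ \varrho\le-5\lam&\text{for $\xi$, in type II}.\end{cases}
\end{equation}
We shall repeatedly use the following bounds. Let $x$ solve $\dot x=\varrho(t)x$ with jumps of size at most $2\rho$ at integer times, and let $\varrho_0>0$ be a constant. Then
\begin{equation}\label{eq:gron}
\begin{aligned}
|x(t)|&\le e^{\varrho_0t}\big(|x(0)|+2(t+1)\rho\big)&&\text{if }\varrho\le\varrho_0,\\
|x(t)|&\le e^{-\varrho_0t}|x(0)|+C\rho&&\text{if }\varrho\le-\varrho_0,
\end{aligned}
\end{equation}
where $C$ depends on $\varrho_0$. The same bounds hold from any other initial time.

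\subsection{Proof of Proposition~\ref{prop:enter}}\label{pf:enter}
Let $\ell=\lceil10L\rceil$ and $n_0=\lceil C_2L\rceil$, where $C_2$ is chosen in step (I). Set $n_*=n_0+4\ell$. Choose $r>0$ with $Q\ge c$ on $[-r,r]^5$.

We restrict the three vectors $\zeta_0$, $\zeta_{n_0-1}$ and $\zeta_{n_0+2\ell-1}$ to this cube. We restrict the other $\zeta_n$, $n<n_*$, by $|\ep\zeta_n|\le\rho$; by (H1), this last event has probability at least $1/2$. Within these restrictions, fix all coordinates of the noise except the following three:
\[
\zeta_0'\in[-r,r]^2,\qquad\text{the $\xi$ coordinate of }\zeta_{n_0-1},\qquad\text{the $a$ coordinate of }\zeta_{n_0+2\ell-1}.
\]
We choose them in this order, from sets of Lebesgue measure at least $c\ep^{146}$, $r$ and $r$ respectively. By Fubini's theorem, the resulting event has probability at least $c\ep^{146}\ge\ep^{150}$.

\smallskip
\textit{(I). Holding the base near its fixed point.}
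The equation $w_{n+1}=Aw_n+\ep\zeta_n'$, $1\le n<n_*$, has a solution in $\R^2$ with $|w_n|\le C\rho$. It is obtained by summing the stable components of the noise forwards and the unstable components backwards. Then
\[
\om_n-w_n=A^{n-1}(\om_1-w_1)\quad\text{in }\T^2 .
\]
As $\zeta_0'$ varies, $\om_1-w_1$ ranges over a square $B_1$ of side $2r\ep$. Let $B_2$ be the ball of radius $\ep^{73}$ about $0$. Applying the exponential mixing of $A$ to Lipschitz bump functions supported in $B_1$ and $B_2$ gives
\[
m(B_1\cap A^{-(n_0-1)}B_2)\ge c\,m(B_1)m(B_2)-Ce^{-cn_0}\ep^{-74}.
\]
For $C_2$ large, this is at least $c\ep^{146}m(B_1)$. We choose $\zeta_0'$ so that $\om_1-w_1$ lies in this intersection.

Since $\|A\|<6$ and $40\log6<72$, we get $|\om_n|\le6^{4\ell}\ep^{73}+C\rho\le C\rho$ for $n_0\le n\le n_*$. Hence $\vartheta_n\ge3/4$ at these times, and $R\le-3$.

\smallskip
\textit{(II). Descending to $\{\xi=0\}$.}
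By Lemma~\ref{lem:exit}, the values of the second free coordinate for which the path stays in the slab during $[n_0,n_0+\ell]$ form a set of diameter at most $e^{-\ell/2}/\ep\le\ep^4$. We choose a value outside this set. Then $|\xi|<\pi-r_0$ at some time in $[n_0,n_0+\ell]$.

Between jumps, $\frac{d}{dt}|\xi|\le-3\sin|\xi|$. The right side is at most $-c|\xi|$ for $|\xi|\le\pi-r_0/2$, and at most $-|\xi|$ for $|\xi|\le\pi/2$. By \eqref{eq:gron}, $|\xi|$ falls below $1$ in a bounded time, and then $|\xi|\le C\rho$ throughout $[n_0+2\ell,n_*]$. This holds for every value of the third free coordinate.

\smallskip
\textit{(III). Approaching the network.}
By Lemma~\ref{lem:exit} again, if the third free coordinate avoids four sets of diameter at most $\ep^4$, the path does not stay in any one source box during $[n_0+2\ell,n_0+3\ell]$. It cannot jump from one source box to another. So at some time in this interval it lies outside all four, and then $H\le1-c$.

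From then until time $n_*$ we have $k\chi\ge1/2$, so \eqref{eq:H} gives $\dot H\le-\frac12(1-H^2)H$. Each jump changes $H$ by at most $2\rho$. By \eqref{eq:gron}, $H$ falls below $1/4$ in a bounded time, and afterwards decays at rate at least $3/8$, up to an error $C\rho$. Thus $H\le C\rho$ at time $n_*$. It follows that $\min(|\sin a|,|\sin b|)\le C\rho^{1/2}$, and so $\operatorname{dist}(v_{n_*},\cN)\le C\ep^{1/4}\le\ep^{1/5}$.\qed

\subsection{Proof of Proposition~\ref{prop:trap}}\label{pf:trap}
Let $n_1=\lceil310L/\lam\rceil$. Let $E$ be the event on which both of the following hold:
\begin{itemize}
\item[(a)] $|\ep\zeta_n|\le\rho$ for all $n<T$;
\item[(b)] there is no integer $n\ge1$, with $n+n_1\le T$, such that the path stays in a saddle box during $[n,n+n_1]$.
\end{itemize}

\smallskip
\textit{(I). The event $E$ has probability at least $1-\ep$.}
By (H1), condition (a) fails with probability at most $C\ep^2$. Fix $n$ and a saddle box, and fix all coordinates of the noise except the $x^u$ coordinate of $\zeta_{n-1}$. By Lemma~\ref{lem:exit}, the values of this coordinate for which (a) holds and the path stays in the box during $[n,n+n_1]$ form a set of diameter at most $e^{-\lam n_1/2}/\ep\le\ep^{154}$. Since $Q(w)\le C(1+|w|)^{-6}$, the probability of such a stay together with (a) is at most $C\ep^{154}$. Summing over $n\le T$ and over the four boxes gives $C\ep^2$.

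\smallskip
The rest of the proof is deterministic. We assume that $E$ holds and follow the path up to time $T$. No stay in a saddle box lasts longer than $n_1+1$.

\smallskip
\textit{(II). Passing along an edge.}
Call a point of $\cN$ \emph{outer} if it lies outside the open cubes of half-side $r_0/2$ about the saddles. The orbit of an outer point reaches $\{|x^s|=r_0/2\}$, at the terminal saddle of its edge, in a bounded time. By Gronwall's inequality there is $C_0\ge1$ with the following property. If the path is within $D$ of an outer point, where $\rho\le D\le\ep^{1/10}$, then it stays within $C_0D$ of that edge until it \emph{enters} the next saddle box. By this we mean that it reaches a position with
\[
|x^s|\le\tfrac34r_0,\qquad|x^u|\le C_0D,\qquad|\xi|\le C_0D .
\]

\smallskip
\textit{(III). Passing a saddle.}
Suppose that the path enters a saddle box with $|x^u|\le\ep^{1/10}$. We measure time $t$ from that moment and use \eqref{eq:rates} and \eqref{eq:gron}. While the path is in the box, $|x^s|\le\frac34r_0e^{-t}+C\rho<r_0$. For $t\le L/(25\lam)$ we also have $|x^u|\le2\ep^{1/10-2/25}<r_0$. So, provided that $\xi$ remains small, the stay lasts at least $L/(25\lam)$, and it ends with
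\[
r_0\le|x^u|\le r_0+\rho,\qquad|x^s|\le\ep^{1/5}.
\]

For type I, suppose that $|\xi|\le4C_0\ep^{1/5}$ on entry. Our choice of $\lam$ gives $7\lam^2(n_1+1)\le L/20$. So throughout the stay
\begin{equation}\label{eq:typeI}
|\xi|\le\ep^{-1/20}\big(4C_0\ep^{1/5}+2(n_1+2)\rho\big)\le5C_0\ep^{3/20}.
\end{equation}
The path therefore leaves within $6C_0\ep^{3/20}$ of an outer point.

For type II, suppose that $|\xi|\le\frac12\ep^{1/10}$ on entry. Then $|\xi|\le\frac12\ep^{1/10}e^{-5\lam t}+C\rho\le\ep^{1/10}$ throughout the stay. At its end, $e^{-5\lam t}\le\ep^{1/5}$, and so $|\xi|\le\ep^{1/5}$. The path therefore leaves within $4\ep^{1/5}$ of an outer point.

\smallskip
\textit{(IV). Induction.}
Suppose that the path leaves a box of type II within $4\ep^{1/5}$ of an outer point. By (II), it enters a box of type I with $|x^u|,|\xi|\le4C_0\ep^{1/5}$. By (III), it leaves this box within $6C_0\ep^{3/20}$ of an outer point. By (II), it enters a box of type II with
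\[
|x^u|,|\xi|\le6C_0^2\ep^{3/20}\le\tfrac12\ep^{1/10}.
\]
By (III), it leaves that box within $4\ep^{1/5}$ of an outer point, and the cycle repeats. During the whole cycle $|\xi|\le\ep^{1/10}$ and $H\le1/2$.

It remains to start the induction. Let $y\in\cN$ be within $\ep^{1/5}$ of $v_0$. If $y$ is outer, then by (II) the path enters a box with $|x^u|,|\xi|\le C_0\ep^{1/5}$, which meets the entry conditions for either type. If $y$ is not outer and has $x^u=0$, these conditions hold at time $0$.

Otherwise $y$ is not outer and has $x^s=0$. Then $|x^s|\le2\ep^{1/5}$ throughout the first stay. During that stay, $\xi$ obeys \eqref{eq:typeI} in type I, and $|\xi|\le2\ep^{1/5}$ in type II. So the path leaves its first box with the bounds stated in (III). In every case the cycle above applies up to time $T$.\qed

\end{document}
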